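\documentclass{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\la}{\mathsf{a}}
\newcommand{\lb}{\mathsf{b}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\e}{e}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\hk}[1]{|\!|\!| #1 |\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Densities for morphic sequences of Pisot growth along squares}
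\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every morphic sequence generated by a substitution of Pisot growth has logarithmic densities along the squares, and we give a formula for them. This class contains the automatic sequences, the fixed points of irreducible Pisot substitutions, and all sequences computed by a finite automaton from the Zeckendorf expansion. For primitive substitutions of Pisot growth we show that ergodic averages along any quadratic polynomial converge at every point of the subshift, that every finite word has a density in the subsequence, and that the subsequence is normal whenever the original sequence has no correlation with linear phases. We also exhibit a primitive automatic sequence whose density along the squares is irrational.
\end{abstract}

\maketitle

\section{Introduction}

A sequence $a(n)$ over a finite alphabet is \emph{morphic} if it is obtained by applying a coding to a fixed point of a substitution. Substitutions of constant length $k$ give the $k$-automatic sequences, such as the Thue--Morse and Rudin--Shapiro sequences (see \cite{AS}). Standard examples of non-constant length are the Fibonacci and Tribonacci words, and the sequence $s_Z(n) \bmod 2$, where $s_Z(n)$ is the number of Fibonacci numbers in the Zeckendorf expansion of $n$.

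A problem going back to Gelfond \cite{Gel} is to describe such sequences along the values of a polynomial $P$. The first question is whether a letter $\alpha$ has a \emph{density}, or at least a \emph{logarithmic density}:
\[
d(a(P(n)),\alpha)=\lim_{x\to\infty}\frac1x\sum_{n\le x}\ind_{[a(P(n))=\alpha]},\qquad
d_{\log}(a(P(n)),\alpha)=\lim_{x\to\infty}\frac1{\log x}\sum_{n\le x}\frac1n\ind_{[a(P(n))=\alpha]}.
\]
For $P(n)=n$, logarithmic densities exist for all morphic sequences by a theorem of Bell \cite{Bell}. For $P(n)=n^2$, Mauduit and Rivat treated the sum of digits \cite{MR09} and the Rudin--Shapiro sequence \cite{MR18}. Normality along squares was proved by Drmota, Mauduit and Rivat \cite{DMR19} for the Thue--Morse sequence and by M\"ullner \cite{Mul} for block-additive functions. Adamczewski, Drmota and M\"ullner \cite{ADM} then showed that every automatic sequence has logarithmic densities along the squares. They raised the corresponding problem for morphic sequences, which they expected to be considerably harder.

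Much less is known for non-constant length. Drmota, M\"ullner and Spiegelhofer \cite{DMS} determined the distribution of $s_Z$ along the primes. Drmota, M\"ullner and Rivat \cite{DMR26} recently treated the sum of digits of polynomial values in linear recurrence numeration systems whose first coefficient is sufficiently large. Without this assumption they list the case of squares as open.\footnote{In integer bases there is progress in higher degree. Spiegelhofer \cite{Spi23} treated the Thue--Morse sequence along cubes, and M\"ullner and Shubin \cite{MS} report that a recent preprint claims a full solution of Gelfond's problem. We use neither.}

In this paper we solve the problem of squares for the following class. We say that a substitution $\sigma$ on a finite alphabet $\cA$ has \emph{Pisot growth} if there are $\lambda>1$ and positive numbers $c(\la)$ such that
\begin{equation}\label{eq:pisot}
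|\sigma^k(\la)|-c(\la)\lambda^k\longrightarrow 0\qquad(k\to\infty)
\end{equation}
for every $\la\in\cA$. (This forces $\lambda$ to be a Pisot number, possibly an integer.) We use the same term for codings of fixed points of $\sigma$. Condition \eqref{eq:pisot} holds for constant length, and for every primitive substitution whose incidence matrix has all eigenvalues but one in the open unit disc. As it involves only lengths, it also holds for every substitution that projects letter by letter onto one of these. It therefore covers all Fibonacci-automatic and Tribonacci-automatic sequences. We do not assume irreducibility, unimodularity or pure discrete spectrum.

Throughout, $P$ is a quadratic polynomial with integer coefficients and leading coefficient $A>0$, and
\[
r_Q(y)=\#\{v \bmod Q: P(v)\equiv y \bmod Q\}.
\]
The finitely many $n$ with $P(n)<0$ are ignored.

\begin{theorem}\label{th:main}
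Let $a(n)$ be a morphic sequence of Pisot growth. Then every letter $\alpha$ has a logarithmic density in $a(P(n))$, and
\begin{equation}\label{eq:formula}
d_{\log}(a(P(n)),\alpha)=\lim_{j\to\infty}\ \lim_{x\to\infty}\frac1{\log x}\sum_{y\le x}\frac{r_{j!}(y)}{y}\,\ind_{[a(y)=\alpha]}.
\end{equation}
If the substitution is primitive, then every finite word has a density in $a(P(n))$.
\end{theorem}

Formula \eqref{eq:formula} says that congruences are the only source of bias. It is a counterpart for squares of \cite[Theorem 1.4]{ADM}, which compares the primes with the integers coprime to a fixed modulus.

We deduce Theorem~\ref{th:main} from a dynamical statement. Ergodic averages along squares converge almost everywhere by Bourgain's theorem \cite{Bou}, but even in uniquely ergodic systems they may diverge at some points \cite{Pav}. For our systems there are no exceptional points.

\begin{theorem}\label{th:dyn}
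Let $\sigma$ be a primitive substitution of Pisot growth, let $(X,T)$ be its subshift and $\mu$ its invariant probability measure. Let $g_0,\dots,g_{m-1}$ be continuous functions on $X$.
\begin{itemize}
\item[\rm(i)] For every $x\in X$ the following limit exists:
\[
\lim_{N\to\infty}\frac1N\sum_{n\le N}\ \prod_{i=0}^{m-1}g_i\bigl(T^{P(n+i)}x\bigr).
\]
\item[\rm(ii)] The limit is $0$ if some $g_i$ is orthogonal in $L^2(\mu)$ to all eigenfunctions of $T$.
\item[\rm(iii)] If $m=1$ and all powers $T^Q$, $Q\ge1$, are ergodic, then the limit is $\int g_0\,d\mu$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{co:normal}
Let $a(n)$ be generated by a primitive substitution of Pisot growth, and put $d_\alpha=d(a(n),\alpha)$. Suppose that for all letters $\alpha$ and all real $\theta$,
\[
\liminf_{N\to\infty}\frac1N\Bigl|\sum_{n<N}\bigl(\ind_{[a(n)=\alpha]}-d_\alpha\bigr)\e(\theta n)\Bigr|=0 .
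\]
Then every word $\alpha_0\cdots\alpha_{m-1}$ has density $d_{\alpha_0}\cdots d_{\alpha_{m-1}}$ in $a(P(n))$. For example, $s_Z(n^2)\bmod q$ is a normal sequence for every $q\ge2$.
\end{corollary}

For primitive automatic sequences in a prime base the densities along squares are rational \cite{ADM}. Whether this holds in all bases was left open in \cite[Section 9.3]{ADM}. It does not.

\begin{theorem}\label{th:irr}
Let $a(n)$ be the fixed point of $0\mapsto 001000$, $1\mapsto 011010$. Then $d(a(n^2),1)$ is irrational.
\end{theorem}

For this sequence each inner limit in \eqref{eq:formula} is rational (see Section~\ref{sec:ex}). So for squares, unlike primes, no single modulus suffices.

Our results do not cover substitutions without Pisot growth or polynomials of higher degree, and they give no rate of convergence.

The proof starts from $P(n+h)=P(n)+P'(n)h+Ah^2$, where $h$ is at most a very small power of $n$. The term $Ah^2$ affects only the lowest block of digits. We remove this block by pairing values of $n$ for which it is the same function of $h$. All other blocks depend linearly on $h$. We remove them too, except for one block of bounded length, which leads to a Gowers norm.

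Removing digits by differencing is due to Mauduit and Rivat \cite{MR09}. The iterated form ending in a Gowers norm is due to Spiegelhofer \cite{Spi20}, and was developed further in \cite{DMS,MS}. Zeckendorf digits are detected by toral coordinates in \cite{DMS}, and Proposition~\ref{pr:factor} is a substitute for this that applies to all substitutions of Pisot growth. Our splitting into a structured and a uniform part is in the spirit of \cite{BKM}, but rests on a theorem of Host, Kra and Maass \cite{HKM}. The position of the remaining block is chosen by a pigeonhole argument akin to Tao's entropy decrement \cite{Tao}.

\subsection{Plan of the paper}
Section~\ref{sec:subst} collects background on substitutions. Section~\ref{sec:struct} contains two structural results: a factorization over blocks of digits, and the splitting just mentioned. The main estimate is proved in Section~\ref{sec:squares}. In Section~\ref{sec:transfer} we deduce Theorems~\ref{th:main} and~\ref{th:dyn}. Section~\ref{sec:ex} treats the Zeckendorf example and Theorem~\ref{th:irr}.

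\subsection{Notation}
We write $\e(x)=\exp(2\pi ix)$, and $\norm{x}$ for the distance from a real number $x$ to $\Z$. Intervals of indices and positions consist of integers, and $\N_0=\{0,1,2,\dots\}$. The symbols $\E$ and $\Prob$ denote averages and probabilities, and $*$ is additive convolution. Constants implied by $O$, $\ll$ and $\asymp$ may always depend on $\sigma$, $P$ and $m$.

\section{Substitutions of Pisot growth}\label{sec:subst}

Until Section~\ref{sec:general}, $\sigma$ is a primitive substitution satisfying \eqref{eq:pisot}.

\subsection{Lengths}
The left side of \eqref{eq:pisot} is a linear recurrence sequence tending to $0$. Hence it is $O(\rho^k)$ for some $\rho$ with $1/\lambda\le\rho<1$, which we fix. The number $\lambda$ is an eigenvalue of the incidence matrix, so it is an algebraic integer. We extend $c$ additively to words. Then $c(\sigma(v))=\lambda c(v)$.

By a \emph{factor} we mean a factor, possibly empty, of some $\sigma^n(\la)$. Every proper prefix of $\sigma^n(\la)$ has the form
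\begin{equation}\label{eq:prefix}
\sigma^{n-1}(p_{n-1})\cdots\sigma(p_1)\,p_0,
\end{equation}
where each $p_i$ is a proper prefix of the image of a letter. Summing a geometric series, and writing a factor as a difference of two prefixes, we get
\begin{equation}\label{eq:length}
|\sigma^k(v)|=\lambda^kc(v)+O(\rho^k)\qquad\text{uniformly for all factors $v$ and all $k\ge0$.}
\end{equation}

Let $\Lambda_r\subset\R$ be the set of sums of $r$ numbers $\pm c(v)$, with $v$ a factor. By \eqref{eq:length}, $\norm{\lambda^k\xi}\ll r\rho^k$ for $\xi\in\Lambda_r$. If $0<|\xi|\le1/2$, we may choose $k$ with $1/(2\lambda)<\lambda^k|\xi|\le1/2$, and then $k\ll_r1$. Thus the non-zero elements of $\Lambda_r$ are bounded away from $0$.

Write $[\xi]_k$ for the integer nearest to $\lambda^k\xi$. We conclude that there is $k_0$ such that, for $k\ge k_0$ and $\xi=\sum\pm c(v_i)\in\Lambda_{12}$,
\begin{equation}\label{eq:freiman}
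[\xi]_k=\sum\pm|\sigma^k(v_i)|,\qquad\text{and}\qquad[\xi]_k=0\iff\xi=0 .
\end{equation}
For a finitely supported function $\varphi$ on $\Lambda_3$ and $k\ge k_0$, let $\varphi^{[k]}$ be its image under the injective map $\xi\mapsto[\xi]_k$. This is a function on $\Z$.

\subsection{The subshift}
The two-sided subshift $(X,T)$ of $\sigma$ is minimal and uniquely ergodic \cite{Que}. Let $\Pi$ be the conditional expectation onto the Kronecker factor, that is, the orthogonal projection of $L^2(\mu)$ onto the closed span of the eigenfunctions. The Host--Kra seminorms \cite{HK} of a bounded real function $v$ are given by
\[
\hk{v}_1=\Bigl|\int v\,d\mu\Bigr|,\qquad \hk{v}_{s+1}^{2^{s+1}}=\lim_{R\to\infty}\frac1R\sum_{n<R}\hk{v\cdot v\circ T^n}_s^{2^s}.
\]
They satisfy $\hk{v}_s\le\norm{v}_{2^s}$. We use three known results.
\begin{itemize}
\item[(F1)] Every eigenfunction has a continuous representative (Host \cite{Host}).
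\item[(F2)] If $\Pi v=0$, then $\hk{v}_s=0$ for all $s$. Indeed, by \cite{HK}, $\hk{v}_s=0$ if $v$ is orthogonal to all nilsystem factors. By \cite[Corollary 3.2]{HKM}, an ergodic system without a Lebesgue component of infinite multiplicity has no nilsystem factors other than rotations. As noted there, this applies to substitution systems, which have finite rank.
\item[(F3)] If $X$ is infinite, then for each $k$ the sets $T^j\sigma^k[\la]$, with $\la\in\cA$ and $0\le j<|\sigma^k(\la)|$, form a clopen partition of $X$, where $[\la]=\{x\in X:x_0=\la\}$ (Moss\'e \cite{Mos}; see also \cite{Que}).
\end{itemize}

In Section~\ref{sec:struct} we assume that $X$ is infinite. We call the sets in (F3) the \emph{floors of level $k$}. Each has measure $\asymp\lambda^{-k}$. A function \emph{has level $k$} if it is constant on each of them, and it then also has every larger level. Given $x\in X$, a \emph{$k$-tile of type $\la$} is an interval $[y,y+|\sigma^k(\la)|)$ with $T^yx\in\sigma^k[\la]$. The $k$-tiles partition $\Z$, and a $(k+1)$-tile of type $\lb$ is divided into $k$-tiles according to the word $\sigma(\lb)$.

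For a finitely supported function $\nu$ on $\Z$ and a function $g$ on $X$, put $g*\nu=\sum_y\nu(y)\,g\circ T^{-y}$. Suppose that $\nu_R$ is a probability measure supported in $[-CR,CR]$ and bounded by $C/R$, with $C$ fixed. By Wiener's lemma,
\begin{equation}\label{eq:wiener}
\Pi g=0\quad\Longrightarrow\quad\norm{g*\nu_R}_2^2\le\frac CR\sum_{|y|\le2CR}|\langle g,g\circ T^y\rangle|\longrightarrow0\qquad(R\to\infty).
\end{equation}

\subsection{Gowers sums}
For a finitely supported $u:\Z\to\C$, put $\Delta_du(y)=u(y)\overline{u(y+d)}$ and
\[
\cG_s(u)=\sum_{y,d_1,\dots,d_s\in\Z}\Delta_{d_1}\cdots\Delta_{d_s}u(y).
\]
For $s\ge2$, $\cG_s^{1/2^s}$ is a norm, invariant under translations and under multiplication by $\e(\theta y)$. A family indexed by $\{0,1\}^s$ is a parallelepiped exactly when all its two-dimensional faces are parallelograms. So by \eqref{eq:freiman},
\begin{equation}\label{eq:invariance}
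\cG_s(\varphi^{[k]})\ \text{ does not depend on $k\ge k_0$, for $\varphi$ supported in $\Lambda_3$.}
\end{equation}

We also recall the \emph{box inequality}, obtained by $r$ applications of Cauchy--Schwarz. Let $z=(z_1,\dots,z_r)$ range over a product of finite sets, and let $G_j$ be bounded by $1$ and independent of $z_j$. Then
\begin{equation}\label{eq:box}
\Bigl|\E_z V(z)\prod_{j=1}^rG_j(z)\Bigr|^{2^r}\le\E_{z^0,z^1}\prod_{\omega\in\{0,1\}^r}\mathcal C^{|\omega|}V(z_1^{\omega_1},\dots,z_r^{\omega_r}),
\end{equation}
where $\mathcal C$ is complex conjugation. The right side is non-negative.

\begin{lemma}\label{le:finitary}
Let $v:X\to[-1,1]$ be continuous, and put $v_{x,Y}(y)=v(T^yx)\ind_{[0\le y<Y]}$. Then
\[
\limsup_{Y\to\infty}\ \sup_{x\in X}\ Y^{-s-1}\cG_s(v_{x,Y})\ll_s\hk{v}_s .
\]
\end{lemma}

\begin{proof}
In the sum defining $\cG_s$, replace $y$ by $y+z_1+\dots+z_s$ and $d_j$ by $d_j-z_j$, and average over $0\le z_j<R_j$. Every factor other than $v_{x,Y}(y+z_1+\dots+z_s)$ is independent of some $z_j$. Apply \eqref{eq:box} for each of the $O_s(Y^{s+1})$ relevant tuples $(y,d_1,\dots,d_s)$, and then H\"older's inequality in $y$. By unique ergodicity the upper limit is
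\[
\ll_s\Bigl(\E_{z^0,z^1}\int\prod_{\omega\in\{0,1\}^s}v\circ T^{z_1^{\omega_1}+\dots+z_s^{\omega_s}}\,d\mu\Bigr)^{1/2^s}.
\]
This tends to $\hk{v}_s$ when $R_1,\dots,R_s$ tend to infinity one after another.
\end{proof}

\section{Structural results}\label{sec:struct}

\subsection{Coordinates for blocks of digits}
For $I\subset\N_0$ and $y\in\Z$, put
\[
\norm{y}_I=\sup_{l\in I}\norm{y\lambda^{-l}},\qquad\eta_0=\frac1{2\lambda}.
\]
The function $\norm{\cdot}_I$ satisfies the triangle inequality. The \emph{$I$-diameter} of a set of integers is the supremum of $\norm{y-y'}_I$ over its pairs of elements.

For an interval $I=[k,k')$, where $k'=\infty$ is allowed, define
\[
S(I,C)=\bigl\{z\in\Z:\ |z|\le C\lambda^{k'},\ \ \norm{z\lambda^{-l}}\le C\rho^{k-l}\text{ for }0\le l<k\bigr\}.
\]
These integers play the role of numbers whose digits vanish outside $I$. Clearly $S(I,C)\pm S(I,C')\subset S(I,C+C')$. By \eqref{eq:length}, applied with $k$ and with $k-l$, every factor $v$ satisfies
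\begin{equation}\label{eq:decay}
\norm{|\sigma^k(v)|\lambda^{-l}}\ll\rho^{k-l}\qquad(0\le l\le k).
\end{equation}
Put $E_0=\log\lambda/\log(1/\rho)$.

\begin{lemma}\label{le:coord}
The following statements hold for $0<\eta<1$, with constants that do not depend on the intervals involved.
\begin{itemize}
\item[\rm(a)] A set of integers of $\N_0$-diameter at most $\eta_0$ has at most one element.
\item[\rm(b)] There are $O_{C,\eta}(1)$ functions $\omega:\Z\to[0,1]$ with sum $1$ such that each set $\{z\in S(I,C):\omega(z)\ne0\}$ has $(\N_0\setminus I)$-diameter at most $\eta$. Each $\omega$ has the form $\sum_\theta c_\theta\e(\theta z)$ with $\sum|c_\theta|\ll_{C,\eta}1$.
\item[\rm(c)] If $I$ is finite, then $|S(I,C)|\ll_C\lambda^{|I|}$.
\item[\rm(d)] Let $I=[k,k')$ be finite. There is $C=C(\eta)$ such that for each $y\in\Z$ some $z\in S(I,C)$ satisfies $\norm{y-z}_I\le\eta$ and $|z|\ll\eta^{-E_0}\lambda^{k'}$. In particular, $\Z$ can be partitioned into $O_\eta(\lambda^{|I|})$ sets of $I$-diameter at most $\eta$.
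\item[\rm(e)] Let $J\subset[0,L)$ be a union of at most two intervals. A set of $J$-diameter at most $\eta_0$ that lies in an interval of length $C\lambda^L$ has $O_C(\lambda^{L-|J|})$ elements.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For every integer $y\neq0$ there is $l\ge0$ with $\eta_0<|y|\lambda^{-l}\le1/2$.

(b) For all but $O_{C,\eta}(1)$ indices $l\notin I$, we have $\norm{z\lambda^{-l}}\le\eta/2$ on $S(I,C)$. Take a smooth partition of unity on $\R/\Z$ with supports of diameter at most $\eta$. Compose it with $z\mapsto z\lambda^{-l}$ for each of the remaining $l\notin I$, and form all products.

(c) Use (b) with $\eta=\eta_0$. By (a), two distinct elements of one of the resulting sets differ by more than $\eta_0\lambda^k$.

(d) We may assume $y\ge0$. By \eqref{eq:prefix}, $y=\sum_i|\sigma^i(p_i)|$ with words $p_i$ of bounded length. Let $z$ be the part of this sum with $k-M\le i<k'+M$. The terms with $i<k-M$ have sum $O(\lambda^{k-M})$, and \eqref{eq:decay} applies to those with $i\ge k'+M$. Hence $\norm{y-z}_I\ll\rho^M$. Moreover $|z|\ll\lambda^{k'+M}$, and $z\in S(I,O_M(1))$ by \eqref{eq:decay}. Choose $M$ so that $\rho^M$ is of the order of a small constant times $\eta$. The last assertion follows from (c).

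(e) Cut the set into $O_C(1)$ pieces of length at most $\eta_0\lambda^L$. Subdivide further by (d), with $\eta=\eta_0$, for each of the at most three intervals forming $[0,L)\setminus J$. By (a), each resulting piece has at most one element.
\end{proof}

\subsection{Factorization over blocks}
Fix a Lipschitz function $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\eta_0/4]$ and $0$ on $[\eta_0/2,\infty)$. The next result turns a convolution into a bounded sum of pointwise products.

\begin{proposition}\label{pr:factor}
Let $I_0,\dots,I_t$ be intervals partitioning $\N_0$. For each $j$ let $u_j$ be bounded by $1$ and supported in $S(I_j,C)$. Then
\[
(u_0*\dots*u_t)(y)=\sum_\tau\prod_{j=0}^tF_{\tau,j}(y)\qquad(y\in\Z),
\]
where $\tau$ takes $O_{C,t}(1)$ values and
\begin{equation}\label{eq:F}
F_{\tau,j}(y)=\sum_zu_j(z)\,\omega_{\tau,j}(z)\,\chi\bigl(\norm{y-y_{\tau,j}-z}_{I_j}\bigr).
\end{equation}
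Here the $y_{\tau,j}$ are integers, and the $\omega_{\tau,j}$ are functions from Lemma~\ref{le:coord}{\rm(b)} with $\eta=\eta_0/(4t)$. We have $|F_{\tau,j}|\le1$ and $|F_{\tau,j}(y)-F_{\tau,j}(y')|\ll\norm{y-y'}_{I_j}$.
\end{proposition}

\begin{proof}
Split each $u_j$ by Lemma~\ref{le:coord}(b), and let $\tau$ index the choices $(\omega_0,\dots,\omega_t)$ for which no $u_j\omega_j$ vanishes identically. Fix $\tau$. Choose $z_j^0$ in the support of $u_j\omega_j$, and put $y_j=\sum_{i\ne j}z_i^0$. For any $z_0,\dots,z_t$ in these supports,
\[
\Bigl\|\sum_{i\ne j}z_i-y_j\Bigr\|_{I_j}\le\eta_0/4\qquad(0\le j\le t).
\]
We claim that
\[
\ind_{[y=z_0+\dots+z_t]}=\prod_{j=0}^t\chi\bigl(\norm{y-y_j-z_j}_{I_j}\bigr).
\]
If $y=\sum z_i$, then every factor equals $1$. Conversely, if no factor vanishes, then $\norm{y-\sum z_i}_{I_j}\le3\eta_0/4$ for every $j$, so $y=\sum z_i$ by Lemma~\ref{le:coord}(a). Multiplying by $\prod_ju_j(z_j)\omega_j(z_j)$ and summing gives the formula.

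The $z$ that contribute to \eqref{eq:F} form a set of $\N_0$-diameter at most $\eta_0$. So the sum has at most one non-zero term, which gives both bounds.
\end{proof}

Orbits give rise to convolutions as follows. For letters $\la,\lb$ let $\varphi_{\ell,\lb,\la}$ be the indicator function of
\[
\{c(p):\ p\la\text{ is a prefix of }\sigma^\ell(\lb)\}\subset\Lambda_1 .
\]
Let $I_0=[0,k_1)$, $I_j=[k_j,k_{j+1})$ for $1\le j<t$, and $I_t=[k_t,\infty)$, where $k_1\ge k_0$. Let $g$ have level $k_1$ and be bounded by $1$. Denote by $g_\la(j)$ its value on the floor $T^j\sigma^{k_1}[\la]$, extended by zero to the other $j\in\Z$. Given $x\in X$, let $o$ be the left endpoint of a $k_t$-tile, and put $O_\la=\{y:T^{o+y}x\in\sigma^{k_t}[\la]\}$. Listing the tiles that contain $o+y$ gives
\begin{equation}\label{eq:conv}
g(T^{o+y}x)=\sum_{\la_1,\dots,\la_t}\Bigl(g_{\la_1}*\varphi^{[k_1]}_{|I_1|,\la_2,\la_1}*\dots*\varphi^{[k_{t-1}]}_{|I_{t-1}|,\la_t,\la_{t-1}}*\ind_{O_{\la_t}}\Bigr)(y).
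\end{equation}
By \eqref{eq:decay}, the factors are supported in $S(I_0,C),\dots,S(I_t,C)$ respectively, with $C$ depending only on $\sigma$.

\subsection{The structured and the uniform part}
We now find a single averaging operator that extracts the structured part at every scale.

\begin{proposition}\label{pr:split}
Let $s\ge2$ and $\eta>0$. There is a finitely supported probability measure $\kappa$ on $\Lambda_2$ with the following properties.
\begin{itemize}
\item[\rm(a)] For all sufficiently large $\ell$, all letters $\la,\lb$ and all $k\ge k_0$,
\[
\cG_s\bigl((\varphi_{\ell,\lb,\la}-\varphi_{\ell,\lb,\la}*\kappa)^{[k]}\bigr)\le\eta\lambda^{\ell(s+1)}.
\]
\item[\rm(b)] For all $k\ge k_0$ and all $g$ of level $k$ bounded by $1$, we have $\|g*\kappa^{[k]}\|_1\le\norm{\Pi g}_2+\eta$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\delta>0$ be small, and let $v_\la$ be the indicator function of $\sigma^{k_0}[\la]$. Choose a finite set $\Theta$ such that each $\Pi v_\la$ is within $\delta$, in $L^2$, of its projection onto the eigenfunctions with eigenvalues $\e(\theta)$, $\theta\in\Theta$.

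Consider the numbers $c(p)$, where $p$ runs over the prefixes of a factor of length $R$. By the pigeonhole principle, there is a set of $\gg_{\Theta,\delta}R$ of them on which each function $\xi\mapsto\e(\theta[\xi]_{k_0})$, $\theta\in\Theta$, varies by at most $\delta$. Let $\kappa_R$ be the law of the difference of two independent uniform elements of this set. The Fourier transform of $\kappa_R^{[k_0]}$ is within $\delta$ of $1$ on $\Theta$. For each fixed $k\ge k_0$, \eqref{eq:wiener} applies to $\kappa_R^{[k]}$. Hence, for all large $R$,
\begin{equation}\label{eq:approx}
\|v_\la*\kappa_R^{[k_0]}-\Pi v_\la\|_2\le4\delta\qquad(\la\in\cA).
\end{equation}
Let $\kappa$ be one of these measures.

(a) The function $v=v_\la-v_\la*\kappa^{[k_0]}$ is continuous and bounded by $1$. By (F2) and \eqref{eq:approx}, $\hk{v}_s\le(16\delta^2)^{1/2^s}$. Take $x\in\sigma^{k_0+\ell}[\lb]$ and $Y=|\sigma^{k_0+\ell}(\lb)|\asymp\lambda^\ell$. For $k=k_0$, the function in (a) agrees with $v_{x,Y}$ except within distance $O_\kappa(1)$ of $0$ and $Y$. So (a) follows from Lemma~\ref{le:finitary} and \eqref{eq:invariance} if $\delta$ is small enough.

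(b) Put $\nu=\kappa-\kappa_R$, with $R$ large. By unique ergodicity and \eqref{eq:freiman}, for any letter $\lb$,
\[
\lambda^k\bigl\|\ind_{\sigma^k[\la]}*\nu^{[k]}\bigr\|_1=\lim_{\ell\to\infty}\frac1{\lambda^\ell c(\lb)}\sum_\xi|(\varphi_{\ell,\lb,\la}*\nu)(\xi)| .
\]
The right side does not depend on $k$, and for $k=k_0$ the left side is $O(\delta)$ by \eqref{eq:approx}. Now $g$ is a combination of $O(\lambda^k)$ translates of the functions $\ind_{\sigma^k[\la]}$, with coefficients bounded by $1$. Therefore
\[
\|g*\kappa^{[k]}\|_1\le\|g*\kappa_R^{[k]}\|_2+O(\delta).
\]
Let $R\to\infty$ with $g$ and $k$ fixed, and apply \eqref{eq:wiener} to $g-\Pi g$.
\end{proof}

\section{The subsequence along squares}\label{sec:squares}

This section proves the following estimate.

\begin{proposition}\label{pr:control}
For all $m\ge1$ and $\varepsilon>0$ there is $\delta>0$ with the following property. Let $g_0,\dots,g_{m-1}$ be continuous functions on $X$, bounded by $1$, with $\norm{\Pi g_{i_0}}_2\le\delta$ for some $i_0$. Then for all sufficiently large $N$, all $x\in X$ and all intervals $J\subset[N,2N)$,
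\[
\Bigl|\sum_{n\in J}\prod_{i<m}g_i(T^{P(n+i)}x)\Bigr|\le\varepsilon N .
\]
\end{proposition}

If $X$ is finite, then $\Pi$ is the identity and the statement is trivial. So let $X$ be infinite. By adding constant functions we may assume $m\ge3$.

\subsection{The lowest digits}
We first show that the values of $P$ do not concentrate on a small set of floors of low level.

\begin{lemma}\label{le:dom}
There is $\gamma_0\in(0,1/2]$ such that for every $\varepsilon>0$ there are $\delta>0$ and $N_0$ with the following property. Let $N\ge N_0$, $k\ge k_0$ and $\lambda^k\le N^{\gamma_0}$. If $g:X\to[0,1]$ has level $k$ and $\int g\,d\mu\le\delta$, then
\[
\sum_{n\le3N}g(T^{P(n)}x)\le\varepsilon N\qquad\text{for all }x\in X .
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:conv} and Proposition~\ref{pr:factor} with $t=1$ and $I_0=[0,k)$. All factors are non-negative, and we bound those belonging to $I_1$ by $1$. This gives $g(T^yx)\le\Phi(y)$, where $0\le\Phi\ll1$. The function $\Phi$ is a non-negative combination of translates of $\chi(\norm{y}_{I_0})$, with coefficients of sum $O(\delta\lambda^k)$. By Lemma~\ref{le:coord}(e), the mean value of $\Phi$ over $\Z$ is $O(\delta)$.

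Let $d$ be the degree of $\lambda$. In this proof $C$ denotes constants depending only on $\sigma$. For $0\le l<k$, the number $\lambda^{k-l}$ is a combination of $1,\lambda,\dots,\lambda^{d-1}$ with integer coefficients $O(C^k)$. So $\Phi(y)$ is a function of
\[
y\lambda^{-k}(1,\lambda,\dots,\lambda^{d-1})\in(\R/\Z)^d,
\]
with supremum and Lipschitz constant $O(C^k)$. Convolve it with the Fej\'er kernel of order $D=\lfloor N^{1/(16d^2)}\rfloor$. If $\gamma_0$ is small enough, we obtain, uniformly in $y$,
\[
\Phi(y)=\sum_\theta c_\theta\e(\theta y)+o(1),\qquad\sum_\theta|c_\theta|\ll C^kD^d .
\]
Here $\theta=\lambda^{-k}\sum_{i<d}m_i\lambda^i$ with integers $|m_i|\le D$. Let $q$ be the absolute value of the norm of $\lambda$, and put $Q=q^k$. Then $Q\theta$ is an algebraic integer whose conjugates are $O(C^kD)$.

Let $\theta$ be irrational, and put $V=N^{1/(4d)}$. For integers $1\le v\le V$, let $j$ be the integer nearest to $2Av\theta$. The norm of $Q(2Av\theta-j)$ is a non-zero integer. For small $\gamma_0$ this gives $\norm{2Av\theta}\gg N^{-1/2}$. By van der Corput's inequality,
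\[
\Bigl|\frac1N\sum_{n\le3N}\e(\theta P(n))\Bigr|^2\ll\frac1V+N^{-1/2}.
\]
So the irrational frequencies contribute $o(N)$ in total, again for small $\gamma_0$.

If $\theta$ is rational, then $Q\theta\in\Z$. Hence the sum over the rational frequencies equals $\Phi_Q(y)+o(1)$, where $\Phi_Q(y)$ is the mean value of $\Phi$ on $y+Q\Z$. The function $\Phi_Q$ is non-negative, bounded and $Q$-periodic, with mean value $O(\delta)$. Also $Q\le N$.

Let $M\ge1$. For large $N$, all but $O(2^{-M}N)$ integers $n\le3N$ satisfy $p^M\nmid P'(n)$ for every prime $p\mid q$. For these $n$ we have $r_Q(P(n))\ll_M1$. Indeed, $P(n+u)-P(n)=u(P'(n)+Au)$, and $p^M$ cannot divide both factors. So if $p^e$ divides the product and $e>M$, then $p^{e-M}$ divides one of the factors, which leaves $O_M(1)$ residues $u$ modulo $p^e$. It follows that
\[
\frac1N\sum_{n\le3N}\Phi_Q(P(n))\ll2^{-M}+O_M(\delta).
\]
Choose first $M$ and then $\delta$.
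\end{proof}

\subsection{Two consequences of the box inequality}

\begin{lemma}\label{le:vn}
Let $I=[k,k+\ell)$, $B=\lambda^\ell$, $S=S(I,C)$ and $r\ge1$. The constants below depend on $C$ and $r$, but not on $k$ or $\ell$.
\begin{itemize}
\item[\rm(a)] Let $V:\Z\to\C$ be finitely supported. For $1\le j\le r$ let $G_j(z_0,\dots,z_r)$ be bounded by $1$ and independent of $z_j$. Then
\[
\Bigl|\sum_{z\in S^{r+1}}V(z_0+\dots+z_r)\prod_{j=1}^rG_j(z)\Bigr|\ll B^{r+1}\Bigl(\frac{\cG_{r+1}(V)}{B^{r+2}}\Bigr)^{1/2^{r+1}}.
\]
\item[\rm(b)] Let $v_0,\dots,v_{m-1}$ be bounded by $1$ and supported in $S$, and put $V_\beta(y)=\prod_{i<m}v_i(y+i\beta)$. Then for each $i_0$,
\[
\sum_{\beta\in\Z}\cG_{r+1}(V_\beta)\ll B^{r+3}\Bigl(\frac{\cG_{m+r+1}(v_{i_0})}{B^{m+r+2}}\Bigr)^{1/2^m}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{le:coord}(c), any sum of boundedly many copies of $S$ has $O(B)$ elements.

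(a) Apply \eqref{eq:box} for each $z_0$, and then H\"older's inequality. By positivity we may extend the sum over $z_0$ to $\Z$. Thus the $2^r$-th power of the left side is at most
\[
|S|^{(r+1)2^r-r-1}\sum_{d_1,\dots,d_r\in S-S}\Bigl|\sum_y\Delta_{d_1}\cdots\Delta_{d_r}V(y)\Bigr|.
\]
By Cauchy--Schwarz, the sum over the $d_j$ is at most $|S-S|^{r/2}\cG_{r+1}(V)^{1/2}$.

(b) We first show that
\begin{equation}\label{eq:ap}
\Bigl|\sum_{y,\beta}\prod_{i<m}v_i(y+(i-i_0)\beta)\Bigr|\ll B^2\Bigl(\frac{\cG_m(v_{i_0})}{B^{m+1}}\Bigr)^{1/2^m}.
\end{equation}
Let $S_0$ consist of the numbers $|\sigma^k(p)|$, with $p$ a prefix of a fixed word $\sigma^\ell(\lb)$. Then $|S_0|\asymp B$ and $S_0\subset S(I,O(1))$. Replace $y$ by $y+\sum_{j\ne i_0}(j-i_0)z_j$ and $\beta$ by $\beta-\sum_{j\ne i_0}z_j$, and average over $z_j\in S_0$. The argument of $v_i$ becomes
\[
y+(i-i_0)\beta+\sum_{j\ne i_0}(j-i)z_j ,
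\]
which does not involve $z_i$ when $i\neq i_0$. In all non-zero terms, $y$, $\beta$ and the numbers $(j-i_0)z_j$ lie in $S(I,O_C(1))$. For each $\beta$, apply (a) with the variables $y$ and $(j-i_0)z_j$. Since $m\ge3$, the restriction on each $z_j$ can be absorbed into a factor that omits a different variable. This proves \eqref{eq:ap}.

Now expand $\cG_{r+1}(V_\beta)$, and apply \eqref{eq:ap} to the functions $\Delta_{d_1}\cdots\Delta_{d_{r+1}}v_i$. Only $O(B^{r+1})$ tuples $(d_j)$ contribute, and
\[
\sum_{d_1,\dots,d_{r+1}}\cG_m(\Delta_{d_1}\cdots\Delta_{d_{r+1}}v_{i_0})=\cG_{m+r+1}(v_{i_0}).
\]
H\"older's inequality gives (b).
\end{proof}

\subsection{One uniform block suffices}
We fix the constants
\[
E=4E_0+7,\quad K=\lceil4(E+1)\rceil,\quad\gamma=\frac{\gamma_0}{3K+3},\quad t=\lceil10/\gamma\rceil,\quad r=2t-1,\quad s=m+r+1 .
\]
For large $N$ put
\[
H=\lfloor N^\gamma\rfloor,\qquad Y_w=H^{3w+3}\quad(0\le w\le K),\qquad k_1=\lceil3\log_\lambda H\rceil,\qquad L=\lceil\log_\lambda(NH)\rceil .
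\]
Thus $Y_K\le N^{\gamma_0}$. For $1\le w\le K$ put $k(w)=\lceil\log_\lambda(Y_w/H)\rceil$.

Let $\ell$ be fixed and $N$ large. For each $w$ we fix a partition of $\N_0$ into consecutive intervals $I_0,\dots,I_t$ such that
\begin{itemize}
\item $I_0=[0,k_1)$ and $I_t=[L,\infty)$;
\item $\lambda^{|I_j|}\le H^{1/4}$ for $0<j<t$;
\item one of the intervals, which we index by the symbol $\star$, is $I_\star=[k(w),k(w)+\ell)$.
\end{itemize}
We call it the \emph{$w$-th partition}. Finally, $\E_h$ denotes the average over $h=h_0+\dots+h_r$, where the $h_j$ are independent and uniform in $[0,H)$.

\begin{proposition}\label{pr:core}
Let $C_0\ge1$ and $\varepsilon>0$. There is $\eta_1>0$ such that the following holds for every $\ell\ge1$, all $N\ge N_0(\ell,C_0,\varepsilon)$ and every $o\in\Z$. The interval $[N,2N)$ can be partitioned into sets $\cN_0,\dots,\cN_K$, with $|\cN_0|\le\varepsilon N$, having the property below.

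Let $1\le w\le K$, and let $(I_j)$ be the $w$-th partition. For $0\le i<m$ let $f_i=u_{i,0}*\dots*u_{i,t}$, where $u_{i,j}$ is bounded by $1$ and supported in $S(I_j,C_0)$. If $\cG_s(u_{i_0,\star})\le\eta_1\lambda^{\ell(s+1)}$ for some $i_0$, then
\[
\sum_{n\in\cN_w}\Bigl|\E_h\prod_{i<m}f_i\bigl(P(n+h+i)-o\bigr)\Bigr|\le\varepsilon N .
\]
\end{proposition}

\begin{proof}
Put $B=\lambda^\ell$. Implied constants may depend on $C_0$, but they depend on $\ell$ only where this is indicated. Terms $o(1)$ tend to $0$ as $N\to\infty$, uniformly in the integer $o$ and the functions $u_{i,j}$. Write $b=b(n)=P'(n)$, so that $b\asymp N$ and
\[
P(n+h)=P(n)+bh+Ah^2 .
\]

\emph{Step 1: the sets $\cN_w$.}
Apply Lemma~\ref{le:coord}(d), with $I=I_0$ and $\eta=H^{-2}$, to both $P(n)-o$ and $b(n)$. Let $D(n)$ be the resulting pair of integers. Both are $O(H^{3+2E_0})$, so $D$ takes at most $H^E$ values. If $D(n)=D(n')$, then
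\begin{equation}\label{eq:match}
\norm{P(n+h)-P(n'+h)}_{I_0}\ll H^{-1}\qquad\text{for }h\ll H .
\end{equation}

Place fewer than $Y_K$ integers at the end of $[N,2N)$ into $\cN_0$, so that the remaining interval $\cN$ has length divisible by $Y_K$. For each $w$, divide $\cN$ into consecutive intervals of length $Y_w$, called \emph{$w$-intervals}. These divisions are nested. Let $\varrho_w(n)$ be the proportion of integers $n'$ in the $w$-interval of $n$ that satisfy $D(n')=D(n)$.

At most $N/H$ integers have $\varrho_K(n)<H^{-E-1}$, and we put them into $\cN_0$. For every other $n$ we have $\varrho_0(n)/\varrho_K(n)\le H^{E+1}$. Hence there is $w\in\{1,\dots,K\}$ with
\begin{equation}\label{eq:good}
\varrho_{w-1}(n)\le H^{1/4}\varrho_w(n).
\end{equation}
We put $n$ into $\cN_w$ for the least such $w$. From now on $w$ is fixed and $k=k(w)$.

\emph{Step 2: removing the lowest block.}
Apply Proposition~\ref{pr:factor} to each $f_i$. This produces $O(1)$ terms. It suffices to show that each of the corresponding quantities
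\[
\Sigma=\E_{n\in\cN}\,\ind_{\cN_w}(n)\Bigl|\E_h\prod_{j=0}^t\prod_{i<m}F_{i,j}\bigl(P(n+h+i)-o\bigr)\Bigr|
\]
can be made arbitrarily small. Here $F_{i,j}$ is of the form \eqref{eq:F}. For $j\ge1$ we have $\norm{A(h+i)^2}_{I_j}\ll H^{-1}$. So, with an error $o(1)$, the $j$-th factor may be replaced by
\[
\Psi_j(n,h)=\prod_{i<m}F_{i,j}\bigl(P(n)-o+b(n)(h+i)\bigr).
\]
Put $\Psi=\Psi_1\cdots\Psi_t$.

A \emph{cell} is the intersection of a $w$-interval with a level set of $D$. By \eqref{eq:match}, the factor with $j=0$ depends, up to $o(1)$, only on $h$ and on the cell of $n$. Remove the absolute value by inserting a unimodular coefficient depending on $n$, and apply Cauchy--Schwarz over $h$ and the cells. This gives
\begin{equation}\label{eq:pair}
\Sigma^2\le\E_{n,n'}\,\ind_{\cN_w}(n)\bigl|\E_h\Psi(n,h)\overline{\Psi(n',h)}\bigr|+o(1),
\end{equation}
where $n$ is uniform in $\cN$ and $n'$ is uniform in the cell of $n$. By symmetry, given $n'$, the variable $n$ is uniform in the cell of $n'$. We write $b=b(n)$ and $b'=b(n')$.

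\emph{Step 3: one variable for each of the other blocks.}
The product in \eqref{eq:pair} consists of $\Psi_\star(n,h)$ and $r$ further factors. Assign the variables $h_1,\dots,h_r$ bijectively to these $r$ factors. Let $0<\eta\le\eta_0/8$ be a small parameter, and put $B_j=\lambda^{|I_j\cap[0,L)|}$. Thus $B_j\le H^{1/4}$ for $j\ge1$.

For the variable assigned to $\Psi_j(n,h)$, partition $[0,H)$ into $O_\eta(B_j)$ \emph{classes} $U$ such that $bU$ has $I_j$-diameter at most $\eta$. For $j<t$ this is possible by Lemma~\ref{le:coord}(d). For $j=t$ we use short intervals, since $bH\ll\lambda^L$. For the variable assigned to $\Psi_j(n',h)$, do the same with $b'$. These last partitions depend only on $n'$. For $h_0$ use the single class $[0,H)$.

In each of the $r$ factors, replace the assigned variable by a fixed representative of its class. The total error is $O(\eta)$. Once $n$, $n'$ and the classes of all variables are fixed, each of these factors is independent of its assigned variable.

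\emph{Step 4: the variables remain spread out in the block $I_\star$.}
By Lemma~\ref{le:coord}(d) there is a map $\zeta:\Z\to S=S(I_\star,C(\eta))$ with $\norm{y-\zeta(y)}_{I_\star}\le\eta$. Put $z_\nu=\zeta(bh_\nu)$ for $0\le\nu\le r$. Let $\mu_\nu$ be the law of $z_\nu$ conditional on $n$, $n'$ and the class of $h_\nu$. We claim that there is $M=M(\eta)$, independent of $\ell$, such that
\begin{equation}\label{eq:spread}
\Prob\bigl(n\in\cN_w,\ \mu_\nu(z_\nu)>M/B\bigr)\le2\eta+o(1)\qquad(0\le\nu\le r).
\end{equation}
Given $n$, $n'$ and the class $U$, the expectation of $\mu_\nu(z_\nu)$ is the probability that $\zeta(bu)=\zeta(bu')$ for independent uniform $u,u'\in U$. This event implies $\norm{b(u-u')}_{I_\star}\le\eta_0/4$. We distinguish two cases.

\emph{Case 1: $h_\nu$ is assigned to $\Psi_j(n,h)$, or $\nu=0$.} For $\nu=0$ take $j=t$ in what follows. Put $J=I_\star\cup(I_j\cap[0,L))$. As $j\ne\star$, we have $\lambda^{|J|}=BB_j$. The classes whose size is less than $\eta$ times the average size have total probability at most $\eta$. The other classes contribute to the expectation of $\mu_\nu(z_\nu)$ at most
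\begin{equation}\label{eq:coll}
O_\eta(B_j)\cdot\Prob\bigl(\norm{b(u-u')}_J\le\eta_0/4\bigr),
\end{equation}
where now $n\in\cN$ and $u,u'\in[0,H)$ are independent and uniform. The event $u=u'$ contributes $O_\eta(B_j/H)=o(1)$.

To treat $u\ne u'$, we count the pairs $(n,q)$ with $1\le q\le H$ and $\norm{bq}_J\le\eta_0/4$. The products $bq$ lie in an interval of length $O(\lambda^L)$, which we cut into pieces of length $H$. Since $J\subset[k_1,L)$, a piece that contains such a product satisfies $\norm{y}_J\le\eta_0/2$ throughout. By Lemma~\ref{le:coord}(e), there are $O(N/(BB_j))$ such pieces. As $b\asymp N$, the values $q$ that occur for one piece lie in a range $q\asymp q_0$. So each piece accounts for at most $\sum_{q\asymp q_0}(H/q+1)\ll H$ pairs. The number of pairs is therefore $O(NH/(BB_j))$, and \eqref{eq:coll} is $O_\eta(1/B)+o(1)$. Markov's inequality gives \eqref{eq:spread}.

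\emph{Case 2: $h_\nu$ is assigned to $\Psi_j(n',h)$.} Approximate the function $\xi\mapsto\chi(\max_{0\le l<\ell}\norm{\xi\lambda^{-l}})$ uniformly on $\R$, within $1/B$, by a finite sum $\sum_\theta c_\theta\e(\theta\xi)$ with distinct real frequencies. This sum depends only on $\lambda$ and $\ell$. At $\xi=y\lambda^{-k}$ it approximates $\chi(\norm{y}_{I_\star})$. For large $N$, its mean value over $y\in\Z$ is $c_0$, so $c_0\ll1/B$ by Lemma~\ref{le:coord}(e). Hence, given $n$, $n'$ and $U$, the expectation of $\mu_\nu(z_\nu)$ is at most
\[
O(1/B)+\sum_{\theta\ne0}|c_\theta|\,W_\theta(n),\qquad W_\theta(n)=\bigl|\E_{u\in U}\e(\theta\lambda^{-k}b(n)u)\bigr|^2 .
\]

Fix $n'$, $U$ and $\theta\ne0$, and recall that $\lambda^k\asymp H^2Y_{w-1}=Y_w/H$. On a $(w-1)$-interval, $W_\theta$ varies by $O_\ell(1/H)$. Expanding the square and summing geometric series shows that its average over a $w$-interval is $1/|U|+O_\ell(1/H)$. By \eqref{eq:good}, every $(w-1)$-interval $J'$ inside the $w$-interval of $n'$ satisfies
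\[
\Prob\bigl(n\in J'\cap\cN_w\bigm|n'\bigr)\le H^{1/4}\,Y_{w-1}/Y_w .
\]
Consequently
\[
\E\bigl(\ind_{\cN_w}(n)W_\theta(n)\bigm|n'\bigr)\le H^{1/4}\bigl(1/|U|+O_\ell(1/H)\bigr).
\]
Now average over the $O_\eta(H^{1/4})$ classes $U$ with weights $|U|/H$. The result is $o(1)$. Thus the expectation of $\ind_{\cN_w}(n)\mu_\nu(z_\nu)$ is $O(1/B)+o(1)$, and \eqref{eq:spread} follows again.

\emph{Step 5: conclusion.}
By \eqref{eq:F},
\[
F_{i,\star}(y)=\sum_z\tilde u_i(z)\,\chi\bigl(\norm{y-y_i-z}_{I_\star}\bigr),
\]
where $\tilde u_i$ is the product of $u_{i,\star}$ and one of the functions $\omega$. By Lemma~\ref{le:coord}(b) and the invariance of $\cG_s$ under modulation, $\cG_s(\tilde u_{i_0})\ll\eta_1B^{s+1}$. Put $\beta=\zeta(b)$. In $\Psi_\star(n,h)$ we replace the argument $P(n)-o+b(h+i)-y_i$ by
\[
y_i'=\zeta(P(n)-o)+z_0+\dots+z_r+i\beta-\zeta(y_i),
\]
at the cost of an error $O(\eta)$.

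For a non-zero term, the difference $e=y_i'-z$ lies in $S(I_\star,O_\eta(1))$ and satisfies $\norm{e}_{I_\star}\le\eta_0/2$. By Lemma~\ref{le:coord}(a) and (b), there are only $O_\eta(1)$ such integers $e$. So the modified factor is a combination, with coefficients bounded by $1$, of $O_\eta(1)$ expressions
\[
V_\beta\bigl(\zeta(P(n)-o)+z_0+\dots+z_r\bigr),\qquad V_\beta(y)=\prod_{i<m}v_i(y+i\beta).
\]
Here $v_i(y)=\tilde u_i(y-\zeta(y_i)-e_i)$. These functions do not depend on $n$, and they are supported in $S(I_\star,O_\eta(1))$.

Before expanding, we discard the event that $\mu_\nu(z_\nu)>M/B$ for some $\nu$. By \eqref{eq:spread} this costs $O(\eta)+o(1)$. Now fix $n$, $n'$ and all classes. For each $\nu$ and each possible value $z$ of $z_\nu$, choose independently an integer $h_\nu(z)$ with the law of $h_\nu$ given $z_\nu=z$. Then $(h_\nu(z_\nu))_\nu$ has the same law as $(h_\nu)_\nu$. For each outcome of these choices, the $r$ factors of Step 3 become functions of $(z_0,\dots,z_r)$, each omitting its assigned variable. The truncated weights $B\mu_\nu(z_\nu)/M\le1$ can be absorbed into these functions, because $r\ge2$. By Lemma~\ref{le:vn}(a), each of the above expressions contributes
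\[
\ll_\eta\bigl(\cG_{r+1}(V_\beta)/B^{r+2}\bigr)^{1/2^{r+1}}.
\]

Finally we average over $n$. By Lemma~\ref{le:coord}(e), applied to an interval of length $O(N)$, each value of $\beta=\zeta(b(n))$ has probability $O(1/B)$. Lemma~\ref{le:vn}(b) and Jensen's inequality now give
\[
\Sigma^2\ll\eta+O_\eta\bigl(\eta_1^{1/2^s}\bigr)+o(1).
\]
Choose first $\eta$, then $\eta_1$, and then $N$ large in terms of $\ell$.
\end{proof}

\subsection{Finishing the proof of Proposition~\ref{pr:control}}
It suffices to obtain the bound $O(\varepsilon N)$. Choose $\delta$ such that Lemma~\ref{le:dom} holds with $\varepsilon/K$ and $4\delta$ in place of $\varepsilon$ and $\delta$.

By uniform continuity, the oscillation of $g_i$ on a floor of level $k'$ is small unless the floor is near the top or the bottom of its tower. So this oscillation is a function of level $k'$ whose integral tends to $0$ as $k'\to\infty$. By Lemma~\ref{le:dom} we may therefore assume, with an error at most $\varepsilon N$, that all $g_i$ have one fixed level and that $\norm{\Pi g_{i_0}}_2\le2\delta$. Moreover,
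\[
\Bigl|\sum_{n\in J}\prod_ig_i(T^{P(n+i)}x)\Bigr|\le\sum_{N\le n<2N}\Bigl|\E_h\prod_ig_i(T^{P(n+h+i)}x)\Bigr|+O(H).
\]

Let $C_0$ be large in terms of $\sigma$. Let $\eta_1$ be given by Proposition~\ref{pr:core} with $\varepsilon K^{-1}|\cA|^{-tm}$ in place of $\varepsilon$. Let $\kappa$ be given by Proposition~\ref{pr:split} with $\eta=\min(\eta_1,\delta)$, and then take $\ell$ large. Let $o$ be the left endpoint of an $L$-tile of $x$, and consider the sets $\cN_w$. For $n\in\cN_w$, $w\ge1$, we use the splitting
\[
g_{i_0}=g_{i_0}*\kappa^{[k]}+\bigl(g_{i_0}-g_{i_0}*\kappa^{[k]}\bigr),\qquad k=k(w).
\]

The first summand is constant on every floor of level $k+\ell$, apart from $O_\kappa(\lambda^k)$ floors near the ends of the towers. By Proposition~\ref{pr:split}(b), its absolute value is therefore bounded by a function $X\to[0,1]$ of level $k+\ell$ with integral at most $3\delta+O_\kappa(\lambda^{-\ell})\le4\delta$. For large $N$ we have $\lambda^{k+\ell}\le Y_K\le N^{\gamma_0}$. By Lemma~\ref{le:dom}, this summand contributes at most $\varepsilon N/K$.

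For the second summand, expand all $g_i$ by \eqref{eq:conv}, using the $w$-th partition. This gives $|\cA|^{tm}$ terms. Passing from $g_{i_0}$ to $g_{i_0}-g_{i_0}*\kappa^{[k]}$ replaces the factor $\varphi^{[k]}_{\ell,\lb,\la}$ belonging to $I_\star$ by $(\varphi_{\ell,\lb,\la}-\varphi_{\ell,\lb,\la}*\kappa)^{[k]}$. This function is bounded by $1$. Once the support of $\kappa$ lies in $[-\lambda^\ell,\lambda^\ell]$, it is supported in $S(I_\star,C_0)$, by \eqref{eq:freiman} and \eqref{eq:decay}. By Propositions~\ref{pr:split}(a) and~\ref{pr:core}, the second summand also contributes at most $\varepsilon N/K$.

Summing over $w$ and adding $|\cN_0|$ completes the proof. \qed

\section{Transfer of densities}\label{sec:transfer}

\subsection{Primitive substitutions}
By a \emph{trigonometric polynomial} on $X$ we mean a finite combination of continuous eigenfunctions. The Kronecker factor is a rotation on a compact abelian group. So by (F1) and the Stone--Weierstrass theorem, if $|g|\le1$, then $\Pi g$ is a limit in $L^2$ of trigonometric polynomials bounded by $1$.

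For $Q\ge1$ let $\Pi_Qg$ be the conditional expectation of $g$ with respect to the $T^Q$-invariant sets. It is a trigonometric polynomial by (F1). Put
\[
M_Q(g,x)=\frac1Q\sum_{y\bmod Q}r_Q(y)\,\Pi_Qg(T^yx).
\]

\begin{proposition}\label{pr:local}
Let $g$ be continuous and $\varepsilon>0$.
\begin{itemize}
\item[\rm(a)] There is $Q_0$ such that for each multiple $Q$ of $Q_0$ and all large $N$,
\[
\Bigl|\sum_{n\in J}\bigl(g(T^{P(n)}x)-M_Q(g,x)\bigr)\Bigr|\le\varepsilon N
\]
for all $x\in X$ and all intervals $J\subset[N,2N)$.
\item[\rm(b)] For each $Q$, the average of $r_Q(y)g(T^yx)$ over an interval tends to $M_Q(g,x)$ as the length of the interval tends to infinity, uniformly in its position and in $x$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume $|g|\le1$.

(a) Let $\Pi_\infty=\lim_j\Pi_{j!}$, and let $\delta>0$ be small. Choose a trigonometric polynomial $p$ with $|p|\le1$ and $\norm{\Pi g-p}_2\le\delta$. Choose $Q_0$ with $\norm{\Pi_\infty g-\Pi_{Q_0}g}_2\le\delta$. If $Q_0\mid Q$, then
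\[
g'=g-\Pi_Qg-(p-\Pi_\infty p)
\]
is continuous, bounded by $4$, and satisfies $\norm{\Pi g'}_2\le2\delta$. Proposition~\ref{pr:control} applies to $g'/4$. All frequencies of $p-\Pi_\infty p$ are irrational, so it contributes $o(N)$ by Weyl's theorem. The function $\Pi_Qg$ contributes $|J|M_Q(g,x)+O(Q)$.

(b) By the mean ergodic theorem, $R^{-1}\sum_{j<R}(g-\Pi_Qg)\circ T^{Qj}$ tends to $0$ in $L^1(\mu)$. For fixed large $R$, unique ergodicity shows that its absolute value has a small average on every sufficiently long piece of an orbit. Since $r_Q$ is bounded and $Q$-periodic, we may replace $g$ by $\Pi_Qg$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:dyn}]
We may assume $|g_i|\le1$. Part (ii) follows from Proposition~\ref{pr:control} by dyadic summation.

For (i), approximate each $\Pi g_i$ by a trigonometric polynomial $p_i$ bounded by $1$. Replace the $g_i$ by the $p_i$ one at a time, applying Proposition~\ref{pr:control} to $(g_i-p_i)/2$. For large $N$ this changes the averages by an arbitrarily small amount. The averages formed with the $p_i$ are finite combinations of Weyl averages, and these converge.

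In (iii) we have $\Pi_Qg_0=\int g_0\,d\mu$ for every $Q$, so the claim follows from Proposition~\ref{pr:local}(a).
\end{proof}

A one-sided fixed point of a primitive substitution extends to a point $x\in X$. So Theorem~\ref{th:dyn}(i) gives the last assertion of Theorem~\ref{th:main}. In Corollary~\ref{co:normal}, write $\ind_{[a(n)=\alpha]}=g_\alpha(T^nx)$ with $g_\alpha$ continuous. By (F1) and unique ergodicity, the hypothesis gives $\Pi(g_\alpha-d_\alpha)=0$. Expanding the product and using Theorem~\ref{th:dyn}(ii) proves the general assertion of the corollary.

\subsection{General substitutions}\label{sec:general}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $a(n)$ be a coding of a fixed point of $\sigma$ with first letter $\la_0$. Put $f(y)=\ind_{[a(y)=\alpha]}$, and let $f_Q(n)$ be the average of $r_Q(y)f(y)$ over $P(n)\le y<P(n+1)$. We claim that for each $\varepsilon>0$ there is $Q_0$ such that, if $Q_0\mid Q$ and $N$ is large,
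\begin{equation}\label{eq:transfer}
\Bigl|\sum_{n\in J}\bigl(f(P(n))-f_Q(n)\bigr)\Bigr|\le\varepsilon N\qquad\text{for all intervals }J\subset[N,2N).
\end{equation}
Note that $0\le f_Q(n)\le2$ for large $n$, since $r_Q$ has mean value $1$.

Consider the directed graph with an edge from $\la$ to each letter of $\sigma(\la)$. Call a letter \emph{final} if no edge leaves its strongly connected component. After replacing $\sigma$ by a power, we may assume that its restriction to each final component is primitive. These restrictions have Pisot growth. Final letters produce only final letters, and every word $\sigma^{|\cA|}(\la)$ contains a final letter. As all weights $c(\la)$ are positive, there is $\vartheta<1$ such that the non-final letters carry a proportion $O(\vartheta^k)$ of the weight of $\sigma^k(\la_0)$.

Fix $k$. Choose $k'$ with $\lambda^{k+k'}\asymp N^2$ such that the prefix $\sigma^{k'}(\sigma^k(\la_0))$ of the fixed point is longer than $P(2N)$. It consists of $O(\lambda^k)$ blocks $\sigma^{k'}(\la)$. For all but $O(\vartheta^kN+\lambda^k)$ integers $n\in[N,2N)$, the interval $[P(n),P(n+1))$ lies inside a block with $\la$ final. On such a block the fixed point agrees with a point of one of finitely many primitive subshifts, and the corresponding $n$ form an interval. Apply both parts of Proposition~\ref{pr:local} to each block, with a small multiple of $\varepsilon\lambda^{-k}$ in place of $\varepsilon$. If $k$ was chosen large enough, this proves \eqref{eq:transfer}.

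The sequence $(a(y),\,y\bmod Q)$ is the image of a morphic sequence under a finite-state transducer, so it is morphic \cite[Section 7.9]{AS}. Every letter of a morphic sequence has a logarithmic density \cite{Bell}. Hence the limit
\[
\mathcal L_Q=\lim_{x\to\infty}\frac1{\log x}\sum_{y\le x}\frac{r_Q(y)f(y)}y
\]
exists. For $P(n)\le y<P(n+1)$ we have $n(P(n+1)-P(n))\sim2y$, and $\log P(x)\sim2\log x$. So the logarithmic averages of $f_Q(n)$ converge to $\mathcal L_Q$. By \eqref{eq:transfer} and partial summation on dyadic intervals, the upper and lower logarithmic densities of $f(P(n))$ are within $2\varepsilon$ of $\mathcal L_Q$ whenever $Q_0\mid Q$. Since $\varepsilon$ is arbitrary, they coincide and equal $\lim_j\mathcal L_{j!}$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{The Zeckendorf sum of digits}
The sequence $s_Z(n)\bmod q$ is the sequence of subscripts in the fixed point, beginning with $\la_0$, of
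\[
\la_i\mapsto\la_i\lb_{i+1},\qquad\lb_i\mapsto\la_i\qquad(i\in\Z/q\Z).
\]
This substitution is primitive, and the lengths of its iterates are Fibonacci numbers $F_k$. To verify the hypothesis of Corollary~\ref{co:normal}, it suffices to show that for $\xi\notin\Z$ and $\theta\in\R$,
\[
S_k=\sum_{n<F_k}\e(\xi s_Z(n)+\theta n)=o(F_k).
\]
Estimates of this kind are well known (compare \cite{DMS,DMR26}), and we include the short argument.

We have $S_{k+1}=S_k+z_kS_{k-1}$ with $z_k=\e(\xi+\theta F_k)$. So $S_{k+1}/F_{k+1}$ is a convex combination of $S_k/F_k$ and $z_kS_{k-1}/F_{k-1}$, with weights at least $1/3$. Hence $\max(|S_k|/F_k,|S_{k-1}|/F_{k-1})$ decreases to a limit. Suppose that the limit is positive. Then $|S_k|/F_k$ tends to this limit as well. By strict convexity of the disc, the arguments of $S_{k+1}$, $S_k$ and $z_kS_{k-1}$ agree up to $o(1)$, so $z_k\to1$. This contradicts $z_{k+1}=\e(-\xi)z_kz_{k-1}$. The proof of Corollary~\ref{co:normal} is complete.

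\subsection{An irrational density}

\begin{proof}[Proof of Theorem~\ref{th:irr}]
We have $a(n)=1$ exactly when the least significant digit of $n$ in base $6$ that lies outside $\{1,4\}$ is $2$.

Every $2$-adic integer $Y$ has a unique expansion $\sum_{l\ge0}\beta_l(Y)6^l$ with $\beta_l(Y)\in\{0,1\}$. The first $i$ digits correspond bijectively to $Y\bmod2^i$. For a Haar-random $x\in\Z_2$ put $Y=\frac1{15}+\frac{x^2}3$, so that
\[
x^2=\sum_{l\ge0}\bigl(1+3\beta_l(Y)\bigr)6^l .
\]
Let $\pi_i=\Prob(\beta_i(Y)=1)$.

For $i\ge1$, consider the residues modulo $6^{i+1}$ whose lowest $i$ digits lie in $\{1,4\}$ and whose next digit is $2$. Each is congruent to $1$ modulo $3$, so it has two square roots modulo $3^{i+1}$. These residues are distinct modulo $2^{i+1}$, and $x^2$ is congruent to one of them exactly when $\beta_i(Y)=1$. No square ends in the digit $2$. The squares whose lowest $i$ digits all lie in $\{1,4\}$ have density $2\cdot3^{-i}$, which tends to $0$. By the Chinese remainder theorem,
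\begin{equation}\label{eq:series}
d(a(n^2),1)=\sum_{i\ge1}2\cdot3^{-i-1}\pi_i .
\end{equation}

Write $\beta_l=\beta_l(1/15)$. With probability $2^{-j-1}$, the number $x$ has valuation $j$, and then $x^2$ is uniform in $4^j(1+8\Z_2)$. In this case the digits of $Y$ below position $2j$ are the $\beta_l$, and those from position $2j+3$ on are uniform. The three digits in between are found by adding $3^{-2j-1}\equiv3$ to $\beta_{2j}+6\beta_{2j+1}+4\beta_{2j+2}$ modulo $8$. They are $1-\beta_{2j}$, $\beta_j'$ and $\beta_j''$, where
\begin{equation}\label{eq:table}
(\beta_j',\beta_j'')=\begin{cases}
(\beta_{2j+1},\,1-\beta_{2j+2})&\text{if }\beta_{2j}=1,\\
(1,\,1-\beta_{2j+2})&\text{if }(\beta_{2j},\beta_{2j+1})=(0,0),\\
(0,\,\beta_{2j+2})&\text{if }(\beta_{2j},\beta_{2j+1})=(0,1).
\end{cases}
\end{equation}
Summing over the valuation of $x$, we find for $j\ge0$ that
\[
\pi_{2j+1}=\frac{1-2^{-j}}2+\frac{\beta_{2j+1}+\beta_j'}{2^{j+1}},\qquad
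\pi_{2j+2}=\frac{1-2^{-j}}2+\frac1{2^{j+2}}+\frac{\beta_j''}{2^{j+1}} .
\]
By \eqref{eq:series}, the density differs by a rational number from
\[
\frac1{27}\sum_{j\ge0}\frac{3(\beta_{2j+1}+\beta_j')+\beta_j''}{18^j}.
\]

The numerators lie between $0$ and $7$, so the sum is an expansion in base $18$. Suppose that it is rational. Then both $\beta_{2j+1}+\beta_j'$ and $\beta_j''$ are eventually periodic in $j$. By \eqref{eq:table}, $\beta_{2j}=0$ if and only if $\beta_{2j+1}+\beta_j'=1$, so $\beta_{2j}$ is eventually periodic. If $\beta_{2j}=1$, then $\beta_{2j+1}$ is determined by $\beta_{2j+1}+\beta_j'$. If $\beta_{2j}=0$, it is determined by $\beta_j''$ and $\beta_{2j+2}$. Thus the whole sequence $(\beta_l)$ is eventually periodic, say with period $p$. Then $\sum_l\beta_l6^l$ is a rational number whose denominator divides $6^p-1$. But this sum equals $1/15$, and $3\nmid6^p-1$, a contradiction.
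\end{proof}

For each fixed $Q$, the sequence $r_Q(y)a(y)$ in this example is $6$-automatic. The densities of its values exist by the proof of Proposition~\ref{pr:local}(b), so they are rational by Cobham's theorem \cite{Cob}. Every $\mathcal L_Q$ is therefore rational, and the limit over $j$ in \eqref{eq:formula} cannot be omitted.

\begin{thebibliography}{99}

\bibitem{ADM} B. Adamczewski, M. Drmota and C. M\"ullner, \emph{(Logarithmic) densities for automatic sequences along primes and squares}, Trans. Amer. Math. Soc. \textbf{375} (2022), 455--499.

\bibitem{AS} J.-P. Allouche and J. Shallit, \emph{Automatic sequences}, Cambridge University Press, 2003.

\bibitem{Bell} J. P. Bell, \emph{Logarithmic frequency in morphic sequences}, J. Th\'eor. Nombres Bordeaux \textbf{20} (2008), 227--241.

\bibitem{Bou} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES \textbf{69} (1989), 5--45.

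\bibitem{BKM} J. Byszewski, J. Konieczny and C. M\"ullner, \emph{Gowers norms for automatic sequences}, Discrete Anal. (2023), Paper No. 4.

\bibitem{Cob} A. Cobham, \emph{Uniform tag sequences}, Math. Systems Theory \textbf{6} (1972), 164--192.

\bibitem{DMR19} M. Drmota, C. Mauduit and J. Rivat, \emph{Normality along squares}, J. Eur. Math. Soc. \textbf{21} (2019), 507--548.

\bibitem{DMR26} M. Drmota, C. M\"ullner and J. Rivat, \emph{Gelfond's polynomial question for linear recurrence based expansions}, arXiv:2612.35125.

\bibitem{DMS} M. Drmota, C. M\"ullner and L. Spiegelhofer, \emph{Primes as sums of Fibonacci numbers}, Mem. Amer. Math. Soc. \textbf{305} (2025), no. 1537.

\bibitem{Gel} A. O. Gelfond, \emph{Sur les nombres qui ont des propri\'et\'es additives et multiplicatives donn\'ees}, Acta Arith. \textbf{13} (1967/68), 259--265.

\bibitem{Host} B. Host, \emph{Valeurs propres des syst\`emes dynamiques d\'efinis par des substitutions de longueur variable}, Ergodic Theory Dynam. Systems \textbf{6} (1986), 529--540.

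\bibitem{HK} B. Host and B. Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. (2) \textbf{161} (2005), 397--488.

\bibitem{HKM} B. Host, B. Kra and A. Maass, \emph{Complexity of nilsystems and systems lacking nilfactors}, J. Anal. Math. \textbf{124} (2014), 261--295; arXiv:1203.3778.

\bibitem{MR09} C. Mauduit and J. Rivat, \emph{La somme des chiffres des carr\'es}, Acta Math. \textbf{203} (2009), 107--148.

\bibitem{MR18} C. Mauduit and J. Rivat, \emph{Rudin--Shapiro sequences along squares}, Trans. Amer. Math. Soc. \textbf{370} (2018), 7899--7921.

\bibitem{Mos} B. Moss\'e, \emph{Reconnaissabilit\'e des substitutions et complexit\'e des suites automatiques}, Bull. Soc. Math. France \textbf{124} (1996), 329--346.

\bibitem{Mul} C. M\"ullner, \emph{The Rudin--Shapiro sequence and similar sequences are normal along squares}, Canad. J. Math. \textbf{70} (2018), 1096--1129.

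\bibitem{MS} C. M\"ullner and A. Shubin, \emph{Prime numbers in several bases}, arXiv:2612.37592.

\bibitem{Pav} R. Pavlov, \emph{Some counterexamples in topological dynamics}, Ergodic Theory Dynam. Systems \textbf{28} (2008), 1291--1322.

\bibitem{Que} M. Queff\'elec, \emph{Substitution dynamical systems: spectral analysis}, 2nd ed., Lecture Notes in Math. 1294, Springer, 2010.

\bibitem{Spi20} L. Spiegelhofer, \emph{The level of distribution of the Thue--Morse sequence}, Compos. Math. \textbf{156} (2020), 2560--2587.

\bibitem{Spi23} L. Spiegelhofer, \emph{Thue--Morse along the sequence of cubes}, arXiv:2308.09498.

\bibitem{Tao} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

\end{thebibliography}

\end{document}
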